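\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\begin{document}
\title{Observability inequalities and Lipschitz domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{observability inequality, heat equation, Lipschitz domain, spectral inequality}
\begin{abstract}
We determine the dimensions in which the heat equation is observable on every bounded Lipschitz domain. In the plane it is observable from every space-time set of positive measure, with no further hypothesis on the domain. In each dimension $n\ge3$ we construct a bounded Lipschitz domain on which it is not observable from any compact subset, in any time. On this domain the Lebeau--Robbiano spectral inequality and null controllability both fail.
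\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$ be a bounded Lipschitz domain, so that $\Omega$ is locally the region above a Lipschitz graph, and let $T>0$. We study the solutions $u(t)=e^{t\Delta}f$, $f\in L^2(\Omega)$, of
\begin{equation}
\p_tu-\Delta u=0\ \text{ in }\Omega\times(0,T),\qquad u=0\ \text{ on }\p\Omega\times(0,T),\qquad u(0)=f.
\end{equation}
Given $\mathcal D\subset\Omega\times(0,T)$ or $\mathcal J\subset\p\Omega\times(0,T)$, one asks for a constant $N$, independent of $f$, such that
\begin{align}
\|u(T)\|_{L^2(\Omega)}&\le N\int_{\mathcal D}|u|\,dx\,dt,\label{int}\\
\|u(T)\|_{L^2(\Omega)}&\le N\int_{\mathcal J}|\p_\nu u|\,dS\,dt.\label{bdy}
\end{align}

For regular domains and open observation sets these inequalities go back to \cite{LR,FI}. Apraiz, Escauriaza, Wang and Zhang \cite{AEWZ} proved \eqref{int} for all sets of positive measure, and \eqref{bdy} for sets of positive measure over an analytic part of $\p\Omega$. Their hypothesis on $\Omega$ is the Lebeau--Robbiano spectral inequality
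\begin{equation}\label{spec}
\|\mathcal E_\lambda f\|_{L^2(\Omega)}\le Ne^{N\sqrt\lambda}\|\mathcal E_\lambda f\|_{L^2(B)},\qquad\lambda>0.
\end{equation}
Here $B$ is a ball with $\overline B\subset\Omega$, and $\mathcal E_\lambda$ is the projection onto the Dirichlet eigenfunctions with eigenvalue at most $\lambda$. They verified \eqref{spec} for Lipschitz domains that are locally star-shaped, a class which contains the convex and the $C^1$ domains.

Later work has allowed observation sets of measure zero \cite{BM,GLMO}, non-analytic boundary patches \cite{CLL} and bounded potentials \cite{WZ}. Each of these papers assumes extra regularity of $\Omega$, local star-shapedness, or \eqref{spec} itself. B\'arcena-Petisco \cite{BP} treated cylinders capped by a Lipschitz graph. The case of a general Lipschitz domain is recorded as open in \cite[\S1.2]{GLMO}, even for open observation sets. The related results on boundary unique continuation in \cite{Tol,CJPP} require a small Lipschitz constant.

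The answer depends on the dimension. For $n\ge3$ put
\[
\mathcal K=\{x_1^2+x_2^2=1,\ x_3=0\}\times[0,1]^{n-3}.
\]

\begin{theorem}\label{T1}
Let $\Omega\subset\R^2$ be a bounded Lipschitz domain and $T>0$. Then \eqref{int} holds for every measurable $\mathcal D\subset\Omega\times(0,T)$ of positive measure.
\end{theorem}

\begin{theorem}\label{T2}
For each $n\ge3$ there is a bounded Lipschitz domain $\Omega\subset\R^n$, with $\mathcal K\subset\p\Omega$, such that for every $T>0$:
\begin{enumerate}
\item[(i)] \eqref{int} fails for $\mathcal D=\omega\times(0,T)$ whenever $\dist(\omega,\mathcal K)>0$;
\item[(ii)] \eqref{bdy} fails for $\mathcal J=\Gamma\times(0,T)$ whenever $\Gamma$ is a compact subset of a smooth open part of $\p\Omega\setminus\mathcal K$.
\end{enumerate}
\end{theorem}

Thus the spectral hypothesis in \cite[Theorem 1]{AEWZ} can be deleted for Lipschitz domains in the plane, and in no higher dimension. The spectral counterparts are the following.

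\begin{theorem}\label{T3}
{\rm(i)} Let $\Omega\subset\R^2$ be a bounded Lipschitz domain, $B_{4R}(x_0)\subset\Omega$ and $c>0$. There is $N$ such that
\[
\|\mathcal E_\lambda f\|_{L^2(\Omega)}\le e^{N\lambda^{2/3}\log\lambda}\|\mathcal E_\lambda f\|_{L^1(\omega)}
\]
for all $f$, all $\lambda\ge2$ and all measurable $\omega\subset B_R(x_0)$ with $|\omega|\ge c$.

{\rm(ii)} For each $n\ge3$ and $p\ge1$ there is a bounded Lipschitz domain in $\R^n$ on which \eqref{spec} fails for every $B$ and $N$, even with $\lambda^p$ in place of $\sqrt\lambda$.
\end{theorem}

Both negative results come from a family of quasimodes.

\begin{theorem}\label{T4}
Let $n\ge3$ and $p>1$. There are a bounded Lipschitz domain $\Omega\subset\R^n$ with $\mathcal K\subset\p\Omega$, numbers $\mu_j\to\infty$ and functions $u_j\in H^1_0(\Omega)$ such that
\[
\|u_j\|_{L^2(\Omega)}=1,\qquad\|(\Delta+\mu_j)u_j\|_{L^2(\Omega)}\le e^{-\mu_j^p},\qquad\sup_{\operatorname{supp}u_j}\dist(\cdot,\mathcal K)\to0.
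\]
\end{theorem}

We do not decide whether the exponent in Theorem \ref{T3}(i) can be lowered to $\sqrt\lambda$. Nor do we find the least Lipschitz constant for which Theorem \ref{T2} holds.

For $n=3$, the domain in Theorem \ref{T4} is a half ball with thin circular grooves cut in its floor. One wall of each groove is spherical and carries a whispering gallery mode. The other wall has oblique ridges, so that the groove is a graph only in directions which wind around the circle. The ridges allow us to put Gaussian beams under a weight that decays as fast as we wish towards the mouth of the groove. The sum of the mode and the beams nearly vanishes on the walls, and a very small displacement of the walls removes the error.

Several ingredients are classical. The sign condition for our beams is H\"ormander's bracket condition \cite{Hor}. For Gaussian beams see \cite{Ral}, and for analytic symbols see \cite{Sj}. Forcing fast decay by raising the frequency is the idea behind the counterexamples of Pli\'s \cite{Pl} and Meshkov \cite{Me}, which concern coefficients rather than boundaries. The exponent $2/3$ arises as in \cite{Me,BK}. The telescoping argument is that of \cite{Mi,PW,AEWZ}.

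Section \ref{S2} deduces Theorems \ref{T1} and \ref{T2} from Theorems \ref{T3} and \ref{T4}. Section \ref{S3} proves Theorem \ref{T3}, and Section \ref{S4} proves Theorem \ref{T4}. Section \ref{S5} gives the consequences for control, and the Appendix contains the proofs of two lemmas. Norms without a subscript are $L^2$ norms.

\section{Interior and boundary observability}\label{S2}

\begin{proof}[Proof of Theorem \ref{T1}]
Shrinking $\mathcal D$, we may assume $\mathcal D\subset B_R(x_0)\times(0,T)$ with $B_{4R}(x_0)\subset\Omega$. By Fubini's theorem, the set $E$ of times at which the slice $\mathcal D_t$ has measure at least $|\mathcal D|/2T$ has positive measure. Apply Theorem \ref{T3}(i) to $\mathcal E_\lambda u(t)$ and use the decay of the high frequencies. For $t\in E$, $0\le s<t$ and $\lambda\ge2$ this gives
\begin{equation}\label{split}
\|u(t)\|\le Ne^{N\lambda^{3/4}}\big(\|u(t)\|_{L^1(\mathcal D_t)}+e^{-\lambda(t-s)}\|u(s)\|\big).
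\end{equation}
Let $l\in(0,T)$ be a density point of $E$. Put $l_k=l+2^{-k}$, $a_k=\|u(l_k)\|$ and $I=\int_{\mathcal D}|u|$. For large $k$, the set $E\cap(l_{k+1}+2^{-k-2},l_k)$ has measure at least $2^{-k-3}$. Average \eqref{split} over this set, with $s=l_{k+1}$ and $\lambda=32^k$. Since $32^{3/4}<14$ and $\lambda(t-s)\ge16^k/4$, there is $k_0$, independent of $f$, with
\[
e^{-15^k}a_k-e^{-15^{k+1}}a_{k+1}\le e^{14^k-15^k}I,\qquad k\ge k_0.
\]
Summing over $k$ gives $\|u(T)\|\le a_{k_0}\le NI$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Use Theorem \ref{T4} with $p=2$, and let $r_j=(\Delta+\mu_j)u_j$. Then
\[
v_j(t):=e^{t\Delta}u_j-e^{-\mu_jt}u_j=\int_0^te^{-\mu_j(t-s)}e^{s\Delta}r_j\,ds.
\]
By the spectral theorem, $\|v_j(t)\|+\|\Delta v_j(t)\|\le2e^{-\mu_j^2}$ for large $j$. Hence $\|e^{T\Delta}u_j\|\ge\frac12e^{-\mu_jT}$ for large $j$. On the other hand, $u_j$ eventually vanishes on $\omega$ and near $\Gamma$. So
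\begin{equation}\label{small}
\|e^{t\Delta}u_j\|_{L^2(\omega)}+\|\p_\nu e^{t\Delta}u_j\|_{L^2(\Gamma)}\le Ce^{-\mu_j^2},\qquad 0<t<T,
\end{equation}
where the second term is bounded by local $H^2$ regularity and the trace theorem. Let $j\to\infty$.
\end{proof}

\section{Spectral inequalities}\label{S3}

We start from the standard computation behind Carleman estimates.

\begin{lemma}\label{Lid}
Let $D$ be a smooth domain in a flat Riemannian manifold and $\lambda\in\R$. Let $\phi,\varphi$ be real and smooth on $\overline D$, with $\varphi$ compactly supported in $\overline D$ and zero on $\p D$. Then $g=e^\phi\varphi$ satisfies
\begin{multline*}
\|e^\phi(\Delta+\lambda)\varphi\|^2\ge\int_D4D^2\phi(\nabla g,\nabla g)+\big[4D^2\phi(\nabla\phi,\nabla\phi)-\Delta^2\phi\big]g^2\\
-2\int_{\p D}\p_\nu\phi\,(\p_\nu g)^2.
\end{multline*}
\end{lemma}

\begin{proof}
Write $e^\phi(\Delta+\lambda)\varphi=g_1+g_2$, where $g_1=(\Delta+|\nabla\phi|^2+\lambda)g$ and $g_2=-2\nabla\phi\cdot\nabla g-g\Delta\phi$. Integration by parts shows that the right side equals $2\int g_1g_2$.
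\end{proof}

\begin{lemma}\label{Lw}
Let $\Omega\subset\R^2$ be a bounded Lipschitz domain and $\mathcal G$ its Green function with a fixed pole. There are $r_0,c>0$ and a bounded harmonic function $\psi\ge1$ on $\{0<\mathcal G<r_0\}$ such that $\nabla\psi\cdot\nabla\mathcal G\ge c|\nabla\mathcal G|>0$ there.
\end{lemma}

\begin{proof}
Let $d=\dist(\cdot,\p\Omega)$. A positive harmonic function which vanishes on a Lipschitz graph has, near the graph, vertical derivative comparable to its value divided by $d$ \cite[Chapter 11]{CS}. Also $|\nabla\mathcal G|\le C\mathcal G/d\le Cd^{\alpha-1}$ near $\p\Omega$, for some $\alpha\in(0,1)$. Patching the vertical directions of finitely many charts, we get a continuous field $X$ with $X\cdot\nabla\mathcal G\ge2c|\nabla\mathcal G|>0$ near $\p\Omega$.

Since $\p\Omega$ has zero area, $X_1-iX_2$ is a uniform limit on $\p\Omega$ of rational functions with poles off $\p\Omega$ (the Hartogs--Rosenthal theorem \cite[Chapter II]{Gam}). So near $\p\Omega$ there is a smooth bounded field $Y$, free of curl and divergence, with $|Y-X|\le c$.

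For small $r_0$, each component of $\{0<\mathcal G<r_0\}$ is an annulus foliated by level curves of $\mathcal G$. The field $\nabla^\perp\mathcal G$ has nonzero circulation along these curves. Hence on each component $Y-a\nabla^\perp\mathcal G=\nabla\psi$ for some constant $a$ and some harmonic $\psi$. Then $\nabla\psi\cdot\nabla\mathcal G=Y\cdot\nabla\mathcal G\ge c|\nabla\mathcal G|$. The bound $|\nabla\psi|\le Cd^{\alpha-1}$ is integrable along vertical segments, so $\psi$ is bounded. Add a constant to make $\psi\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
(i) The metric $|\nabla\psi|^2dx^2$ is flat, and $\psi$ is a Euclidean coordinate for it. Apply Lemma \ref{Lid} in this metric on $\{r<\mathcal G<r_0\}$, with $\phi=\tau\psi^2/2$ and $\lambda=0$. On $\{\mathcal G=r\}$ we have $\p_\nu\phi\le0$. Since $|\nabla\psi|\ge c$, we obtain
\[
\tau^{3/2}\|e^\phi\varphi\|\le C\|e^\phi\Delta\varphi\|
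\]
in the Euclidean norms, for $\varphi\in H^2$ vanishing on $\{\mathcal G=r\}$ and near $\{\mathcal G=r_0\}$. The constant does not depend on $r$.

Let $K$ be the compact set $\{\mathcal G\ge r_0/2\}$. Let $\chi$ be a cutoff equal to $1$ off $K$ and to $0$ on $\{\mathcal G\ge3r_0/4\}$, and put $w=\chi e^\phi$. Given $v\in H^1_0(\Omega)$ with $\Delta v\in L^2$, let $v_r$ be its orthogonal projection onto $H^1_0(\{\mathcal G>r\})$ for the Dirichlet inner product. Then $\Delta v_r=\Delta v$ in $\{\mathcal G>r\}$, and $v_r\to v$ in $H^1_0(\Omega)$ as $r\to0$. Taking $\varphi=\chi v_r$, we get for $\tau\ge1$
\[
\|wv\|\le C\tau^{-3/2}\|w\Delta v\|+e^{C\tau}\|v\|_{H^1(K)}.
\]

Suppose $f=\mathcal E_\lambda f$ and $\|f\|=1$. Put $f_j=(-\Delta/\lambda)^jf$, so that $\|f_j\|\le1$. If $\tau$ is a large multiple of $\lambda^{2/3}$, then
\[
\|wf_j\|\le\tfrac12\|wf_{j+1}\|+e^{C\tau}\|f_j\|_{H^1(K)}.
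\]
We have $w\le e^{C\tau}$, and $w\ge1$ off $K$. Iterating $k$ times, with $k$ a large multiple of $\tau$, we find
\begin{equation}\label{iter}
1\le e^{C\tau}\max_{j\le k}\|f_j\|_{H^1(K)}.
\end{equation}

The function $\cosh(y\sqrt{-\Delta})f$ is harmonic in $\Omega\times\R$. Hence $f$ extends holomorphically to a fixed complex neighborhood of any compact subset of $\Omega$, with bound $Ce^{\sqrt\lambda}$. For such functions, smallness on a set of positive measure propagates with a H\"older exponent (\cite{Ves}, \cite[Theorem 4]{AEWZ}). With a chain of balls and the two-constants theorem, this gives $|f|\le Ce^{\sqrt\lambda}\|f\|_{L^1(\omega)}^\vartheta$ on a fixed complex neighborhood of $K$, where $\vartheta>0$ is fixed. By Cauchy's estimates, the maximum in \eqref{iter} is at most $(Ck)^{2k+1}e^{\sqrt\lambda}\|f\|_{L^1(\omega)}^\vartheta$. This proves (i).

(ii) Use Theorem \ref{T4} with $p+1$ in place of $p$, and take $\lambda=2\mu_j$. Then $\|u_j-\mathcal E_\lambda u_j\|\le e^{-\mu_j^{p+1}}$, while $u_j=0$ on $B$ for large $j$. So $\|\mathcal E_\lambda u_j\|\ge1/2$ and $\|\mathcal E_\lambda u_j\|_{L^2(B)}\le e^{-\mu_j^{p+1}}$.
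\end{proof}

\section{Quasimodes}\label{S4}

In this section $p>1$ is fixed and $\gamma=16p$. We choose, in this order, a large number $Q$, a small $\e>0$ and a large integer $m$. Unless we say otherwise, the constants $C,c$ and those in $O(\cdot)$ depend only on $p$ and $Q$. We write $a\lesssim b$ if $a\le m^Cb$ for all large $m$. Put
\[
s_-=m^{-\gamma},\quad s_0=m^{-1/4},\quad s_+=m^{-1/8},\quad A=\tfrac18m^{1/2},\quad\delta=e^{-m^{1/5}}.
\]
Let $m'=m+\frac12$, let $\sqrt\lambda=m+O(m^{1/3})$ be the first positive zero of the Bessel function $J_{m'}$, and let $P=\Delta+\lambda$. We use coordinates $(s,\theta,y)$ in $\R^3$ defined by
\[
x=e^{-y}\big(\cos(s-s_0)\cos\theta,\ \cos(s-s_0)\sin\theta,\ \sin(s-s_0)\big),
\]
and write $\nabla'=(\p_s,\p_\theta)$.

\subsection{The groove and the weights}
For $0<s<1$ let
\begin{gather*}
M=m^{1/4}\big[(s/s_0)^\gamma+(s_0/s)^{1/4}\big],\qquad F=m^{1/4}\big[\gamma^{-1}(s/s_0)^\gamma+4(s_0/s)^{1/4}\big],\\
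\kappa=sF'/M,\qquad q(s,\sigma)=\sum_{j\ge0}e^{-x_j-1/x_j}\cos(2^j\sigma),\quad\text{where }x_j=2^js/Q^2.
\end{gather*}
Then $|\kappa|\le1$ and $|q|\le1$, and $|\kappa|\ge1/2$ when $|s/s_0-1|\ge1/4$. Write $\langle\cdot\rangle$ for the mean in $\sigma$. Some $x_j$ lies in $[1,2]$, so $\langle q^2\rangle\ge e^{-5}/2$. Put
\[
\beta=\tfrac12\kappa q-\tfrac14\kappa^2\big(q^2-\langle q^2\rangle\big).
\]
On functions of mean zero, let $I$ be $Q^2/s$ times the primitive in $\sigma$ of mean zero. The functions $q$, $Iq$, $\beta$, $I\beta$, $I^2\beta$, and their images under each operator $(s\p_s)^i(Q^{-2}s\p_\sigma)^j$, are bounded independently of $Q$ and $m$. This follows by termwise differentiation, because a nonzero frequency $2^i\pm2^j$ has modulus at least $\min(2^i,2^j)$.

Now substitute $\sigma=s-\theta$ and define
\[
h=\e s\exp(Q^{-1}Iq),\qquad\Phi_0=-F+Q^{-3}MI^2\beta,\qquad\Phi=\Phi_0+\tfrac12y^2\,\nabla'\Phi_0\cdot\nabla'\log h.
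\]
Since $\p_\sigma I=Q^2/s$, for large $Q$ we have
\begin{equation}\label{h}
\tfrac12\e s\le h\le2\e s,\qquad(\p_s+\p_\theta)h\ge\tfrac56\e.
\end{equation}
Moreover, \emph{with error constants depending only on $p$}, we have $s\nabla'\log h=Qq\,(1,-1)+O(1)$ and
\begin{equation}\label{jets}
\begin{gathered}
\frac sM\nabla'\Phi_0=(-\kappa,0)+O(Q^{-1}),\qquad\frac{s^2}M\p_y^2\Phi=-Q\kappa q+O(1),\\
\frac{s^2}M\nabla'^2\Phi_0=Q\beta\begin{pmatrix}1&-1\\-1&1\end{pmatrix}+O(1).
\end{gathered}
\end{equation}

The reference groove is $G=\{s_-/2<s<2s_+,\ 0<y<h\}$. Its walls are $\Gamma_0=\{y=0\}$ and $\Gamma_1=\{y=h\}$, and $\Gamma=\Gamma_0\cup\Gamma_1$. On $G$,
\begin{equation}\label{Phi}
-5M\le\Phi\le-M/(2\gamma),\qquad|\nabla^j\Phi|\le C_jMs^{-j}.
\end{equation}
Our goal is the following result.

\begin{proposition}\label{P}
There are functions $b_0,b_1$ of $(s,\theta)$, with $C^2$ norms at most $e^{-m^{1/6}}$, and a real $U\in H^2\cap H^1_0$ of
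\[
G_b=\{s_-<s<s_+,\ b_0<y<h+b_1\},
\]
such that $U$ vanishes near $s=s_-$ and for $s\ge2s_+/3$, $\|U\|\ge1$ and $\|PU\|\le e^{-2\lambda^p}$.
\end{proposition}

Let $\Lambda=(\lambda s^2+M^2)^{1/2}\ge m^{1/4}$, $\tau=\sqrt\e\,\Lambda$ and $E=e^A\cos^m(s-s_0)$. Let $\chi$ be a fixed cutoff function of $s/s_0$, equal to $0$ for $|s/s_0-1|\le3/5$ and to $1$ for $|s/s_0-1|\ge4/5$. Define $W=e^{\phi_1}+e^{\phi_2}+e^{\phi_3}$, where
\begin{gather*}
\phi_1=\Phi+\tau(e^{-y/h}-1),\qquad\phi_2=\Phi+\tau(e^{y/h-1}-1),\\
\phi_3=\log E+\chi\Phi+\tau(e^{-y/h}-1).
\end{gather*}
We record that
\begin{equation}\label{E}
\begin{gathered}
E\le e^{A(1-4(s/s_0-1)^2)},\qquad E\ge e^{A/2}\ \text{ for }|s/s_0-1|\le\tfrac13,\\
M\le Cm^{7/16}=o(A)\ \text{ for }1/m\le s\le3s_0.
\end{gathered}
\end{equation}
Also $\tau/A\to\infty$ for $|s/s_0-1|\le3/5$. These facts give:
\begin{itemize}
\item $e^{\Phi-\tau}\le W\le3e^A$ in $G$, and $W\le3e^\Phi$ where $|s/s_0-1|\ge3/5$;
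\item $W$ is comparable to $e^\Phi+E$ on $\Gamma_0\cap\{|s/s_0-1|\le3/5\}$, and to $e^\Phi$ on the rest of $\Gamma$.
\end{itemize}

Rescaling $s$ and replacing $y$ by $y/h$ maps $G$ onto a fixed set. The derivatives of this map, of its inverse and of $\log W$ are $\lesssim1$, up to any fixed order. So the usual elliptic, trace and Sobolev inequalities hold in $G$ with constants $\lesssim1$, also with the weights $W^{\pm1}$.

The \emph{collar} of a wall is the set of points of $G$ whose $y$-distance to that wall is less than $m^{-C_1}$. We fix $C_1$ so large that $h$, $W$, $e^\Phi$ and the moduli of the exponentials in Lemma \ref{Lbeam} vary only by bounded factors across a collar. Let $\chi_i$ be a cutoff supported in the collar of $\Gamma_i$ and equal to $1$ near $\Gamma_i$, with derivatives $\lesssim1$. A \emph{test function} is a real $\varphi\in C^\infty(\overline G)$ which vanishes on $\Gamma$ and near the two ends of $G$.

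\begin{lemma}\label{Lcar}
Test functions satisfy $\|W\varphi\|\lesssim\|WP\varphi\|+\|W\p_\nu\varphi\|_{L^2(\Gamma)}$.
\end{lemma}

\begin{proof}
Let $\phi$ be one of the $\phi_i$. It has the form $\Psi+\tau(e^{-Y}-1)$, where $Y$ is $y/h$ or $1-y/h$, and $|\nabla^j\Psi|\le C\Lambda s^{-j}$ for $1\le j\le4$. With $\mathbf e$ the unit vector in the direction of $y$,
\[
\nabla\phi=\frac\tau h\big(\mp e^{-Y}\mathbf e+O(\sqrt\e)\big),\qquad D^2\phi=\frac\tau{h^2}\big(e^{-Y}\mathbf e\otimes\mathbf e+O(\e)\big).
\]
Also $|\Delta^2\phi|\le C\tau h^{-4}$ and $\lambda\le\tau^2h^{-2}$. For $g=e^\phi\varphi$, Lemma \ref{Lid} gives
\[
\int\tau^3h^{-4}g^2\le C\e\int\tau h^{-2}|\nabla g|^2+C\|e^\phi P\varphi\|^2+C\int_\Gamma|\nabla\phi|(\p_\nu g)^2.
\]
Multiplying $e^\phi P\varphi$ by $\tau h^{-2}g$ and integrating by parts gives
\[
\int\tau h^{-2}|\nabla g|^2\le C\int\tau^3h^{-4}g^2+\|e^\phi P\varphi\|^2.
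\]
For small $\e$ the gradient term is absorbed. Add the three resulting estimates.
\end{proof}

\subsection{An approximate solution}
The next two lemmas are proved in the Appendix. In both, $j$ runs over $0,\dots,3$.

\begin{lemma}\label{Lbeam}
For each $z\in\Gamma$ there is a complex $U_z\in C^\infty(\overline G)$, supported in $|s-s(z)|\le s(z)/20$, with the following properties.
\begin{enumerate}
\item[(i)] In $G$, $|\nabla^jU_z|\lesssim e^{\Phi+C\e^2M}$ and $|\nabla^jPU_z|\lesssim e^{\Phi-c\Lambda}$.
\item[(ii)] $U_z$ vanishes on the wall containing $z$, and $|\nabla^jU_z|\lesssim e^\Phi$ in the collar of that wall. Moreover $|\p_yU_z(z)|\ge e^{\Phi(z)}$.
\item[(iii)] If $|s(z)/s_0-1|\ge1/4$, then $|\nabla^jU_z|\lesssim e^{\Phi-c\e^2M}$ in the collar of the other wall.
\end{enumerate}
\end{lemma}

Property (iii) is where the ridges are used. It is not available near $s_0$, where $F$ has its minimum. There we use instead the Dirichlet eigenfunction of the unit ball
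\[
V=E\,e^{im\theta}e^{y/2}J_{m'}(\sqrt\lambda\,e^{-y}).
\]
Let $\zeta=\zeta_1(s)\zeta_2(s)$, where the cutoff $\zeta_1$ rises from $0$ to $1$ on $[1/m,2/m]$ and $\zeta_2$ falls from $1$ to $0$ on $[2s_0,3s_0]$.

\begin{lemma}\label{Lseed}
{\rm(i)} We have $|\nabla^jV|\lesssim E$ in $G$, $|\p_yV|\ge E$ on $\Gamma_0$, and $|\nabla^j(\zeta V)|\lesssim e^{\Phi-A/2}$ in the collar of $\Gamma_1$.

{\rm(ii)} There is $U_*\in C^\infty(\overline G)$ such that, in $G$,
\[
|\nabla^j(U_*-\zeta V)|\lesssim e^{\Phi-A},\qquad|\nabla^jPU_*|\lesssim e^{-A/2}W.
\]
\end{lemma}

\begin{lemma}\label{Lapp}
There is a real $u\in C^\infty(\overline G)$, vanishing on $\Gamma$, such that:
\begin{enumerate}
\item[(a)] $|Pu|+|\nabla Pu|\lesssim\delta W$ in $G$;
\item[(b)] $|\nabla^ju|\lesssim W$ in the collars, for $j\le3$;
\item[(c)] $\int_\Gamma|W^{-1}\p_yu|^{-1/2}\,dS\lesssim1$;
\item[(d)] $e^A\lesssim\|u\|_{L^2(G\cap\{|s/s_0-1|<1/3\})}$;
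\item[(e)] $|u|+|\nabla u|\lesssim e^{-M/(4\gamma)}$ where $s\le2s_-$ or $s\ge s_+/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z$ range over an $m^{-C_2}$-net, of cardinality $\lesssim1$, in the set
\[
\Gamma_1\cup\big(\Gamma_0\cap\{|s/s_0-1|\ge1/4\}\big).
\]
If $C_2$ is large, Lemma \ref{Lbeam}(ii) shows that at each point of this set some $U_z$ has $|\p_yU_z|\ge e^\Phi/2$. By Lemma \ref{Lseed} and \eqref{E}, it follows that at each point of $\Gamma$ one of the functions $U_z,U_*$ has $y$-derivative of modulus at least $cW$. Put
\[
u_1=\re\Big(c_*U_*+\sum_zc_zU_z\Big),
\]
with independent coefficients, uniformly distributed in the square $[1,2]+i[1,2]$. At each point of $\Gamma$, the random variable $W^{-1}\p_yu_1$ has a density bounded by $C$. Hence the expectation of the integral in (c), for $u_1$, is bounded. Fix coefficients for which $u_1$ satisfies (c).

Properties (a), (b), (d) and (e) for $u_1$ follow from Lemmas \ref{Lbeam} and \ref{Lseed}, together with \eqref{Phi}. For (a), take $\sqrt\e<c/2$, so that $e^{\Phi-c\Lambda}\le e^{-c\Lambda/2}W$. For (d), note that $V$ dominates the other terms. The only beams not covered by Lemma \ref{Lbeam}(iii) are based on $\Gamma_1$ and supported in $|s/s_0-1|\le1/3$. On that part of $\Gamma_0$ they are $\lesssim1$, while $W\ge e^{A/2}$.

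The same bounds show that $u_1|_\Gamma$ and its tangential derivatives up to order three are $\lesssim\delta W$. Extend the functions $u_1|_{\Gamma_i}$ independently of $y$, and set
\[
u=u_1-\chi_0\,u_1|_{\Gamma_0}-\chi_1\,u_1|_{\Gamma_1}.
\]
This does not change $\p_yu_1$ on $\Gamma$, and it preserves the other estimates.
\end{proof}

\subsection{Moving the walls}
Let $G'=G\cap\{s_-<s<s_+\}$. For a pair $b=(b_0,b_1)$ of functions of $(s,\theta)$, let $Z_b=(\chi_0b_0+\chi_1b_1)\p_y$.

\begin{lemma}\label{Linv}
There is a linear map $f\mapsto(w,b)$, defined for real $f\in L^2(G)$, such that $P(w-Z_bu)=f$ in $G$, $w=0$ on $\Gamma$, and
\[
\|w/W\|_{H^2(G')}+\|b\|_{C^2}\lesssim\|f/W\|.
\]
\end{lemma}

\begin{proof}
Use $(s,\theta)\in\R\times\mathbb T$ as coordinates on each wall, and write $dS=\varrho\,ds\,d\theta$. For a test function $\varphi$, put $g=W\p_\nu\varphi$ and $a=\varrho W^{-1}\p_yu$ on $\Gamma$. By Lemma \ref{Lcar}, elliptic regularity and the trace theorem,
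\begin{equation}\label{tr}
\|g\|_{L^4}+\|g\|_{H^{1/2}}\lesssim\|WP\varphi\|+\|g\|_{L^2}.
\end{equation}
Write $g^2=|ag|^{2/9}|a|^{-2/9}|g|^{16/9}$ and apply H\"older's inequality with exponents $9,\frac94,\frac94$. By (c),
\[
\|g\|_{L^2}\lesssim\|ag\|_{L^2}^{1/9}\|g\|_{L^4}^{8/9}.
\]
By (b), $\|a\|_{C^1}\lesssim1$. Interpolation therefore gives $\|ag\|_{L^2}\lesssim\|ag\|_{H^{-4}}^{1/9}\|g\|_{H^{1/2}}^{8/9}$. With \eqref{tr} and Young's inequality, these bounds yield $\|g\|_{L^2}\lesssim\|WP\varphi\|+\|ag\|_{H^{-4}}$. Lemma \ref{Lcar} now gives
\[
\|W\varphi\|\lesssim\|WP\varphi\|+\|ag\|_{H^{-4}}.
\]

Thus the functional $(WP\varphi,ag)\mapsto\int f\varphi$ has norm $\lesssim\|f/W\|$ on a subspace of $L^2\times H^{-4}$. The Riesz theorem on the closure of this subspace gives $v$ and $b$, linear in $f$, with $\|v/W\|+\|b\|_{H^4}\lesssim\|f/W\|$ and
\[
\int_Gf\varphi=\int_GvP\varphi+\int_\Gamma b\,\p_yu\,\p_\nu\varphi\,dS.
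\]
In two variables $H^4\subset C^2$. By Green's formula, $w=v+Z_bu$ satisfies $\int wP\varphi=\int(f+PZ_bu)\varphi$ for all test functions. So $w$ is a very weak solution of $Pw=f+PZ_bu$ with zero data on $\Gamma$. By (b), $|Z_bu|+|PZ_bu|\lesssim\|b\|_{C^2}W$. Elliptic regularity up to $\Gamma$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P}]
For small $b$, the map $\Psi_b:y\mapsto y+\chi_0b_0+\chi_1b_1$ is a $C^2$ diffeomorphism of $G'$ onto $G_b$. Let $P_bv=[P(v\circ\Psi_b^{-1})]\circ\Psi_b$. The coefficients of $P_b$ are smooth functions of the position and of the derivatives of $b$ up to order two, and $P_b=P$ outside the collars. Moreover
\[
P_b=P+Z_bP-PZ_b+R_b,
\]
where the coefficients of the second order operator $R_b$ vanish to second order at $b=0$.

Given $f$, let $(w,b)$ be as in Lemma \ref{Linv}, and define
\[
\mathcal N(f)=\mathbf 1_{G'}\big[f-P_b(u+w)\big]=-\mathbf 1_{G'}\big[Pu+Z_bPu+(P_b-P)w+R_bu\big].
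\]
Write $\|f\|_*=\|f/W\|$. On the ball $\|f\|_*\le\sqrt\delta$, properties (a) and (b) give
\[
\|\mathcal N(f)\|_*\lesssim\delta,\qquad\|\mathcal N(f)-\mathcal N(f')\|_*\lesssim\sqrt\delta\,\|f-f'\|_*.
\]
So for large $m$, $\mathcal N$ is a contraction of this ball. At its fixed point, $P_b(u+w)=0$ in $G'$ and $\|b\|_{C^2}+\|w/W\|_{H^2(G')}\lesssim\sqrt\delta$.

Let $U$ be $(u+w)\circ\Psi_b^{-1}$ times a cutoff in $s$, supported in $(s_-,2s_+/3)$ and equal to $1$ on $[2s_-,s_+/2]$. Since $W\le3e^A$, (d) gives $\|U\|\ge1$. Wherever the cutoff varies, $M\ge cm^{2p+1/4}$ and $W\le3e^{-M/(2\gamma)}$. Hence (e) gives $\|PU\|\lesssim\exp(-cm^{2p+1/4})$, and so $\|PU\|\le e^{-2\lambda^p}$ for large $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
First let $n=3$, and keep $Q$ and $\e$ fixed. For $j\ge1$ take the groove $G_b$ for a large $m=m_j$. Translate it by $-\frac34s_+e_3$, dilate it by $R_j=1+2^{-j}$, and call the result $G_j$. Choose $m_j\to\infty$ so large that $G_j$ lies within $2^{-j-3}$ of the circle of radius $R_j$ in $\{x_3=0\}$. The $G_j$ are then disjoint. The end $s=s_+$ of $G_j$ lies in $\{x_3>0\}$, and the part $s\le2s_+/3$ lies in $\{x_3<0\}$. Put
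\[
\Omega=\{|x|<2,\ x_3>0\}\cup\bigcup_jG_j.
\]
Let $u_j$ be the transported function $U$, normalized and extended by zero, and let $\mu_j=\lambda/R_j^2$. These have the required properties.

It remains to check that $\Omega$ is Lipschitz. This needs proof only near the annulus $\{x_3=0,\ 1\le|x|\le7/4\}$. By \eqref{h}, the field $\p_s+\p_\theta+\frac\e2\p_y$ increases each of the functions
\[
s,\qquad y-b_0,\qquad h+b_1-y
\]
at a rate at least $\e/4$. Their gradients have length at most $2$. As $m\to\infty$, this field tends uniformly on $G_b$ to $X=e_3+e_\theta-\frac\e2e_r$, written in the cylindrical frame. So for large $m_j$ the three functions, and also $x_3$, increase on $G_j$ in every direction within $\e/20$ of $X$.

A short segment in such a direction which starts in $G_j$ can leave $G_j$ only through the end $s=s_+$. It then remains in the half ball. Since $X$ is continuous, near each point of the annulus $\Omega$ is stable under small translations by the vectors of a fixed open cone. An open set with this property is locally the region above a Lipschitz graph.

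For $n>3$ take $\Omega\times(0,1)^{n-3}$, which has the same cone property. Multiply $u_j$ by the first eigenfunction of the cube, and add $(n-3)\pi^2$ to $\mu_j$.
\end{proof}

\section{Applications}\label{S5}

Consider the controlled equation
\begin{equation}\label{ctrl}
\p_tu-\Delta u=\mathbf 1_{\mathcal D}\,v\ \text{ in }\Omega\times(0,T),\qquad u=0\ \text{ on }\p\Omega\times(0,T),\qquad u(0)=u_0.
\end{equation}

\begin{corollary}
Let $\Omega\subset\R^2$ be a bounded Lipschitz domain and let $\mathcal D$ have positive measure. For each $u_0\in L^2(\Omega)$ there is a control with $\|v\|_{L^\infty}\le N\|u_0\|$ for which the solution of \eqref{ctrl} has $u(T)=0$.
\end{corollary}

\begin{proof}
Let $\varphi(t)=e^{(T-t)\Delta}f$. By Theorem \ref{T1}, applied to the time reflection of $\mathcal D$, the functional $\varphi|_{\mathcal D}\mapsto-\int u_0\varphi(0)$ is bounded by $N\|u_0\|$ in the $L^1(\mathcal D)$ norm. The Hahn--Banach theorem represents it by some $v\in L^\infty(\mathcal D)$. For this control, $\int u(T)f=0$ for all $f$.
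\end{proof}

\begin{corollary}
Let $\Omega$ be the domain of Theorem \ref{T2}, $T>0$ and $\mathcal D=\omega\times(0,T)$ with $\dist(\omega,\mathcal K)>0$. Then some $u_0\in L^2(\Omega)$ cannot be driven to zero at time $T$ by any $v\in L^2(\mathcal D)$.
\end{corollary}

\begin{proof}
Suppose that every $u_0$ can be driven to zero. By duality, each $u_0$ then satisfies $|(u_0,e^{T\Delta}f)|\le C(u_0)\|e^{t\Delta}f\|_{L^2(\mathcal D)}$ for all $f$. The uniform boundedness principle gives $\|e^{T\Delta}f\|\le C\|e^{t\Delta}f\|_{L^2(\mathcal D)}$. For $f=u_j$ this contradicts \eqref{small}.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{Lbeam}]
\emph{Step 1: scaling.} Freeze $s,M,\Lambda,\kappa,q,\beta$ at their values at $z$. Let $X=(X',X_3)$ be Cartesian coordinates centered at $z$ and divided by $s$. Choose them with $X_3=0$ tangent to the wall, and with axes within $O(\e)$ of the directions $\p_s,\p_\theta,\p_y$. Put
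\[
\mu=M/\Lambda\in(0,1),\qquad\Theta=(\Phi-\Phi(z))/M.
\]
Then $s^2P=\Delta_X+\Lambda^2(1-\mu^2)$.

The series defining $h$ converges in a complex neighborhood of $z$ of radius $cs$. So the wall through $z$ is a graph $X_3=f(X')$, where $f$ is holomorphic and $O(\e)$ in a fixed complex ball, and $f(0)=0$, $\nabla f(0)=0$. For $|X'|\le c$, the other wall lies in $\e/4\le|X_3|\le4\e$.

The $C^3$ norm of $\Theta$ is bounded near $0$. The $y^2$ term in $\Phi$ was chosen so that $\p_y\Phi=0$ on $\Gamma_0$ and $\p_y\Phi-\nabla'h\cdot\nabla'\Phi=O(\e^3M/s)$ on $\Gamma_1$. The Euclidean metric differs from $ds^2+d\theta^2+dy^2$ by $O(s_+)$. Hence, for large $m$,
\[
\p_3\Theta(0)=O(\e^2),\qquad\nabla_{X'}\p_3\Theta(0)=O(\e).
\]
The quantities $v=\nabla_{X'}\Theta(0)$, $H=\nabla^2_{X'}\Theta(0)$ and $\p_3^2\Theta(0)$ are given by \eqref{jets}, up to errors $O(\e)$. In particular $|v|\le2$.

\emph{Step 2: the frequency.} Let $k^2=1-\mu^2+\mu^2|v|^2$. We choose $\xi\in\R^2$ and $\eta\ge1/7$ with $\xi\perp v$ and $|\xi|^2+\eta^2=k^2$. We also choose a real symmetric matrix $L$ with $|L|\le C$ and $Lv=-H\xi$. Put
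\[
\mathcal B=\mu^2Hv\cdot v+H\xi\cdot\xi+\eta^2\p_3^2\Theta(0).
\]
If $|s/s_0-1|<1/4$, then $\mu$ is small, and we take $\xi=0$, $\eta=k$, $L=0$.

Otherwise $|v|\ge1/3$, so $L$ exists for any $\xi$, and $k\ge1/3$. In this case take
\[
\omega=\big(\tfrac12-\tfrac14\kappa q\big)^{-1}\in[\tfrac43,4],\qquad\eta^2=\frac{k^2+\mu^2|v|^2}{1+\omega}\le k^2.
\]
Then $\mu^2|v|^2+|\xi|^2=\omega\eta^2$. By \eqref{jets}, with errors independent of $Q$,
\begin{equation}\label{br}
\mathcal B=Q\eta^2(\omega\beta-\kappa q)+O(1)=\tfrac14Q\eta^2\omega\kappa^2\langle q^2\rangle+O(1)\ge2,
\end{equation}
provided $Q$ is large. This fixes $Q$.

\emph{Step 3: the phases.} For $0\le\rho\le\mu$ put $\zeta_\rho=\rho v+i\xi$ and $K_\rho=\rho H-\frac14\mathrm{Id}+iL$. Let $S^\rho=S^\rho_\pm$ solve
\begin{gather*}
\nabla S\cdot\nabla S=\rho^2|v|^2-|\xi|^2-\eta^2,\qquad\p_3S(0)=\pm i\eta,\\
S(X',f(X'))=\zeta_\rho\cdot X'+\tfrac12K_\rho X'\cdot X'.
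\end{gather*}
By the Cauchy--Kovalevskaya theorem, $S^\rho$ and $\p_\rho S^\rho$ are holomorphic and bounded in a fixed complex ball. For $\rho=\mu$ we have $\nabla S\cdot\nabla S=-(1-\mu^2)$.

Let $T^\rho$ be the second order Taylor polynomial of the solution when $f=0$. Differentiating the equation gives
\[
\nabla_{X'}\p_3T^\rho=\pm iK_\rho\zeta_\rho/\eta,\qquad\p_3^2T^\rho=-K_\rho\zeta_\rho\cdot\zeta_\rho/\eta^2.
\]
The choice of $L$ gives $\operatorname{Im}(K_\rho\zeta_\rho)=-\xi/4$. With $\ell=|X'\mp X_3\xi/\eta|$, it follows that for real $X$
\[
\re T^\rho=\rho\big(v\cdot X'+\tfrac12HX'\cdot X'\big)-\frac{\ell^2}8-\frac{\rho X_3^2}{2\eta^2}\Big(\rho^2Hv\cdot v+H\xi\cdot\xi-\frac\rho4|v|^2\Big).
\]
For general $f$, the Taylor polynomial is obtained by replacing $K_\rho$ with $K_\rho\mp i\eta D^2f(0)$. So $R^\rho=\re(S^\rho-T^\rho)$ satisfies
\[
|\p_\rho R^\rho|\le C(\e+|X|)|X|^2,\qquad|D^2R^0|\le C(\e+|X|).
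\]

The gradient of $S^0$ is constant along the characteristic through $0$, where it equals $i(\xi,\pm\eta)$. This characteristic contains the real line $\ell=0$. Hence $\re S^0$ and its gradient vanish on that line, as do $\re T^0$ and its gradient. Therefore $|R^0|\le C(\e+|X|)\ell^2$.

Now integrate in $\rho$, expand $\Theta$, and use $|X|^2\le C(\ell^2+X_3^2)$. For $S_\pm=S^\mu_\pm$ we obtain
\begin{multline*}
\re S_\pm-\mu\Theta=-\frac{\ell^2}8-\frac{\mu X_3^2}{2\eta^2}\Big(\mathcal B-\frac\mu4|v|^2\Big)\\
+O\big((\e+|X|)(\ell^2+\mu X_3^2)+\mu\e^2|X_3|\big).
\end{multline*}
Fix a small $r=r(p,Q)$, and then take $\e$ small. In $G\cap\{|X'|\le r\}$, the difference $\re S_\pm-\mu\Theta$ is at most:
\begin{itemize}
\item $C\mu\e^2$ everywhere;
\item $-c$ where $|X'|\ge r/2$;
\item $0$ on the wall through $z$, since $|X_3|\le C\e|X'|^2$ there;
\item $-c\mu\e^2$ on the other wall, when \eqref{br} holds.
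\end{itemize}

\emph{Step 4: the amplitudes.} For $S=S_\pm$ let $\mathcal T=2\nabla S\cdot\nabla+\Delta S$. Solve $\mathcal Ta_0=0$ and $\mathcal Ta_{j+1}=-\Delta a_j$, with $a_0=1$ and $a_{j+1}=0$ on $X_3=f(X')$. A holomorphic change of variables straightens this surface and the transversal field $\nabla S\cdot\nabla$. The quotients $\tilde a_j=a_j/a_0$ then satisfy $\p_3\tilde a_{j+1}=\mathcal L\tilde a_j$, where $\mathcal L$ has order two and bounded holomorphic coefficients.

Let $d=r_1-|X_1|-|X_2|-|X_3|$ in the new variables, with $r_1$ fixed and small. By Cauchy's estimates, $|a|\le d^{-j}$ implies $|\mathcal La|\le C(j+1)(j+2)d^{-j-2}$. Integrating in $X_3$, we get by induction $|\tilde a_j|\le C^j(j+1)!\,d^{-j}$. Put $a_\pm=\sum_{j\le c\Lambda}\Lambda^{-j}a_j$, with $c$ small. In a fixed complex ball, $a_\pm$ is bounded and
\[
e^{-\Lambda S_\pm}\big(\Delta+\Lambda^2(1-\mu^2)\big)\big(a_\pm e^{\Lambda S_\pm}\big)=O(e^{-c\Lambda}).
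\]
We may assume that this ball contains $\{|X|\le2r\}$. Let $\tilde\chi(X')$ be a cutoff equal to $1$ for $|X'|\le r/2$ and supported in $|X'|<r$, and set
\[
U_z=e^{\Phi(z)}\tilde\chi\,\big(a_+e^{\Lambda S_+}-a_-e^{\Lambda S_-}\big).
\]
This function vanishes on the wall through $z$, and $\p_3U_z(0)=e^{\Phi(z)}(2i\eta\Lambda+O(1))$. Since $\Lambda\mu\Theta=\Phi-\Phi(z)$, the four bounds of Step 3 give (i)--(iii). Each derivative costs only a power of $m$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lseed}]
(i) We use three facts from \cite[\S\S10.14, 10.21]{DLMF}. First, $|J_{m'}|\le1$ on the positive axis. Second, $\sqrt\lambda\,|J_{m'}'(\sqrt\lambda)|$ is of order $m^{1/3}$. Third,
\[
|J_{m'}(m'x)|\le\exp\big(-\tfrac13m'(1-x^2)^{3/2}\big),\qquad0<x\le1.
\]
With interior estimates, the first two facts give the first two claims. The third gives $|\nabla^jV|\lesssim Ee^{-my^{3/2}/4}$ for $y\ge m^{-1/2}$ in $G$. In the collar of $\Gamma_1$ this is at most $e^{-A}$ when $s\ge s_0/4$, because $ms_0^{3/2}=m^{5/8}$. When $s\le s_0/4$ we already have $E\le e^{-A}$. The third claim now follows from \eqref{Phi} and \eqref{E}.

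(ii) Let $\varrho=e^{-y}\cos(s-s_0)$. For a function $g(s,y)$,
\begin{gather*}
P(e^{im\theta}\varrho^{-1/2}g)=e^{im\theta}\varrho^{-1/2}e^{2y}(\p_s^2+\p_y^2-\mathcal V)g,\\
\mathcal V=(m^2-\tfrac14)\sec^2(s-s_0)-\lambda e^{-2y}.
\end{gather*}
We work in $D=\{-s_0/2<s<3s_+,\ |y|<3\e(s+s_0)\}$, with the conformal coordinates
\[
\alpha+i\alpha'=5^{-\gamma}Ae^{-i\pi/4}Z^\gamma,\qquad Z=1+(s+iy)/s_0.
\]
In these coordinates the operator is a positive multiple of $\p_\alpha^2+\p_{\alpha'}^2-\tilde{\mathcal V}$, where $\tilde{\mathcal V}$ is a positive constant times $|Z|^{2-2\gamma}\mathcal V$. The vector $\p_\alpha$ makes an angle $\pi/4+O(\e)$ with $\p_s$. In $D$, for large $m$,
\[
\p_y\mathcal V\ge m^2,\qquad|\p_s\mathcal V|\le\e m^2,\qquad|\mathcal V|\le C\e m^2(s+s_0),\qquad|\nabla\log|Z||\le\frac1{s+s_0}.
\]
Hence $\p_\alpha\tilde{\mathcal V}\ge0$. For real $\varphi\in C_0^\infty(D)$ and $g=e^{-\alpha}\varphi$, we have in the new coordinates
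\[
\|e^{-\alpha}(\Delta-\tilde{\mathcal V})\varphi\|^2=\|(\Delta+1-\tilde{\mathcal V})g\|^2+4\|\p_\alpha g\|^2+2\int\p_\alpha\tilde{\mathcal V}\,g^2.
\]
By Poincar\'e's inequality, $\|g\|\lesssim\|e^{-\alpha}(\Delta-\tilde{\mathcal V})\varphi\|$. By duality, $(\Delta-\tilde{\mathcal V})w=f$ has a solution in $D$ with $\|e^\alpha w\|\lesssim\|e^\alpha f\|$.

The source $P(\zeta_2V)$ is supported in $2s_0\le s\le3s_0$. There it is $\lesssim e^{-3A}$ by \eqref{E}, as are its derivatives, and $\alpha\le A$. We thus find $\tilde w$, of the form $e^{im\theta}\varrho^{-1/2}w(s,y)$, with $P\tilde w=P(\zeta_2V)$. Interior estimates give $|\nabla^j\tilde w|\lesssim e^{-2A-\alpha}$ on $\overline G$, for each fixed $j$. Since $\alpha\ge cA(s/s_0)^\gamma$, we have $A+\alpha\ge5M$ for $s\ge1/m$. So $|\nabla^j\tilde w|\lesssim e^{\Phi-A}$ there.

Put $U_*=\zeta_1(\zeta_2V-\tilde w)$. Then $PU_*$ is supported in $1/m\le s\le2/m$. In that range $PU_*$ and its derivatives are $\lesssim e^{-A}$, while $W\ge e^{\Phi-\tau}\ge e^{-Cm^{7/16}}$. This proves (ii).
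\end{proof}

\end{document}
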